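\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
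\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\RCD}{RCD}

\begin{document}

\title[On Laplacian bounds of Cordes type]{On Laplacian bounds of Cordes type under lower Ricci bounds and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Krylov--Safonov Harnack inequality for $\tr(a\Hess u)=0$ under a lower Ricci bound alone, provided that $|a-\Id|\le\kappa<1$. For every $\kappa>1$ it fails on Ricci-flat four-manifolds. At $\kappa=1$, where ellipticity may degenerate, a local maximum principle survives. It yields the Kotschwar--Ni gradient estimate for $p$-harmonic functions, uniformly as $p\downarrow1$, and the interior estimate for the inverse mean curvature flow, with no bound on the sectional curvature.
\end{abstract}

\maketitle

\section{Introduction}

Local estimates for elliptic equations in non-divergence form are usually proved with barriers built from the distance function. A lower Ricci bound controls the Laplacian of the distance, but not the other traces of its Hessian. For this reason several basic estimates have been available only under stronger curvature assumptions. In this note we study the inequality
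\begin{equation}\label{eq:intro}
\Delta f\ge-\kappa|\Hess f|\,,
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm. It is satisfied by the subsolutions of $\tr(a\Hess f)=0$ whenever $|a-\Id|\le\kappa$. Allowing constants that depend on the manifold only through its dimension and a lower Ricci bound, we prove that:
\begin{itemize}
\item[1)] For $\kappa<1$ the Harnack inequality holds, see Theorem \ref{thm:harnack};
\item[2)] For $\kappa=1$ a local maximum principle holds, see Theorem \ref{thm:max};
\item[3)] For every $\kappa>1$ both fail, even for uniformly elliptic operators on Ricci-flat four-manifolds, see Theorem \ref{thm:counter}.
\end{itemize}

We recall what was known. For uniformly elliptic operators in divergence form, a lower Ricci bound suffices for the Harnack inequality \cite{SC}. The non-divergence theory of Krylov and Safonov \cite{KS} was extended by Cabr\'e \cite{Cabre} to manifolds of non-negative sectional curvature. The later works \cite{Kim,WZabp} reach a pure Ricci assumption for the Laplacian, while for general operators they need further control on the curvature or on the Hessian of the distance. To our knowledge it has remained open whether a Ricci bound is enough. By 3) the answer is negative in general. By 1) it is positive under the classical condition of Cordes \cite{Cordes}, whose constant is therefore sharp in every dimension $n\ge4$.

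The endpoint $\kappa=1$ covers the trace of the Hessian on an arbitrary field of hyperplanes. Exploiting this, we:
\begin{itemize}
\item[a)] Prove that a positive $p$-harmonic function $v$ on a ball $B_R(o)$ with $\Ric\ge-K$ satisfies
\[
(p-1)|\nabla\log v|(o)\le C(n)\big(R^{-1}+\sqrt K\big)
\]
for all $1<p\le3$ (see Theorem \ref{thm:pharm});
\item[b)] Obtain the corresponding estimate for every weak solution of the inverse mean curvature flow (see Theorem \ref{thm:imcf});
\item[c)] Show that proper hypersurfaces of bounded mean curvature, in complete manifolds with Ricci curvature bounded below, are stochastically complete (see Theorem \ref{thm:stoch}).
\end{itemize}

Item a) settles a problem going back to Kotschwar and Ni \cite{KN}. They proved an estimate which is uniform as $p\downarrow1$, as required by Moser's approach \cite{Moser} to the inverse mean curvature flow, but they assumed a lower bound on the sectional curvature. Wang and Zhang \cite{WZp} weakened this to a Ricci bound, at the price of a constant that blows up as $p\downarrow1$. Mari, Rigoli and Setti \cite{MRS} obtained uniform estimates under Ricci bounds, which are global and involve the gradient on the boundary. As for b), the interior estimate of Huisken and Ilmanen \cite[Section 3]{HI} requires an upper Hessian bound for a function comparable to the squared distance.

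Our regularization step follows the argument by which Gigli, Mondino and Semola \cite[Section 4]{GMS} pass from pointwise to distributional Laplacian bounds. The Hopf--Lax semigroup almost preserves the pointwise inequality, and it also produces a crude distributional bound. The size of the latter is irrelevant: it only serves to make the sharp pointwise inequality integrable. We use this step to treat \eqref{eq:intro} in the viscosity sense. The estimates themselves rest on a second envelope, namely the solution of an obstacle problem for the Laplacian. The main new observation is that the Bochner identity gives this envelope a reverse H\"older inequality, which can be iterated by changing the envelope at each step.

Several ingredients have older origins. Regularization by sup-convolution is due to \cite{LL,Jensen}. The combination of the Cordes condition with the integrated Bochner identity goes back to \cite{Cordes,Talenti}, and was used for the $p$-Laplacian on $\RCD$ spaces in \cite{BV}. The special role of codimension one under Ricci bounds appears in the eigenvalue estimate of Choi and Wang \cite{CW}, which suggested our treatment of the endpoint, and in the recent Sobolev inequality of Deng \cite{Deng}.

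\medskip

We leave open the Harnack inequality for uniformly elliptic operators at $\kappa=1$, the optimal threshold in dimension three, and the following.

\textbf{Open question:} does the estimate in a) hold on $\RCD(-K,n)$ spaces?

\section{Some preliminaries and notation}

Throughout, $M$ is a smooth connected Riemannian manifold without boundary, of dimension $n\ge2$. All balls appearing in the statements are assumed to be relatively compact. We write $B_r=B_r(o)$. Unless otherwise stated, $C$ and $c$ are positive constants depending only on $n$.

We call $(M,o)$ \emph{normalized} if $B_{100}$ is relatively compact and $\Ric\ge-1$ on it. In this case integrals are taken with respect to $\meas:=\vol/\vol(B_1)$. Besides the Bishop--Gromov and Laplacian comparison theorems, we use the local Sobolev inequality \cite{SC}: with $N:=n+1$,
\begin{equation}\label{eq:sobolev}
\|h\|_{2N/(N-2)}\le C\big(\|\nabla h\|_2+\|h\|_2\big)\qquad\text{for all }h\in W^{1,2}_0(B_3)\,.
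\end{equation}
For $W\in W^{2,2}_\loc$ and $h$ Lipschitz with compact support, the Bochner identity and a density argument give
\begin{equation}\label{eq:bochner}
\int h\big(|\Hess W|^2+\Ric(\nabla W,\nabla W)\big)=\int\Delta W\dive(h\nabla W)-\int\Hess W(\nabla h,\nabla W)\,.
\end{equation}

We also need the classical theory of the obstacle problem, see \cite{KiSt,GM}. The boundedness of $g$ below is the Lewy--Stampacchia inequality.

\begin{lemma}[Obstacle problem]\label{lem:obstacle}
Let $B$ be a ball, $m>0$ and $\sigma\in L^\infty(B)$. Let $\varphi$ be Lipschitz on $B$, with distributional Laplacian bounded from below. Let $G\in W^{1,2}(B)$ satisfy $G\ge\varphi$ and $(m^2-\Delta)G\ge\sigma$. Then there exists $F\in G+W^{1,2}_0(B)$ such that $\varphi\le F\le G$ and
\[
(m^2-\Delta)F=\sigma+g\,,\qquad 0\le g\in L^\infty(B)\,,\qquad g=0\ \text{ a.e. on }\{F>\varphi\}\,.
\]
\end{lemma}

By the Calder\'on--Zygmund theory, $F\in W^{2,q}_\loc(B)$ for all $q<\infty$. In particular $F$ is $C^1$, and at almost every point it has a second order Taylor expansion given by its weak derivatives.

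Finally, if $P\in W^{1,2}_0(B)$ solves $(m^2-\Delta)P=h$ with $0\le h\in L^2(B)$, then
\begin{equation}\label{eq:L1}
P\ge0\qquad\text{and}\qquad m^2\int_BP\le\int_Bh\,.
\end{equation}
The second inequality follows by testing with $\min\{1,P/\eps\}$ and letting $\eps\downarrow0$.

\section{Laplacian bounds of Cordes type and main results}

For $\kappa\in[0,1]$ and a symmetric tensor $S$ we set
\[
\cC_\kappa(S):=\tr S+\kappa|S|=\max_{|a-\Id|\le\kappa}\tr(aS)\,.
\]
This function is positively homogeneous, subadditive and non-decreasing in $S$.

\begin{definition}[Viscosity bounds]
Let $f$ be upper semicontinuous and let $\Psi:[0,\infty)\to\R$ be continuous. We say that $\cC_\kappa(\Hess f)+\Psi(|\nabla f|)\ge0$ on a set $E$ \emph{in the viscosity sense} if
\[
\cC_\kappa(\Hess\chi(x))+\Psi(|\nabla\chi(x)|)\ge0
\]
whenever $x\in E$, $\chi$ is $C^2$ near $x$, and $f-\chi\le f(x)-\chi(x)$ in a neighbourhood of $x$ in $M$.
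\end{definition}

By a quadratic perturbation, one may also use test functions that merely have a second order Taylor expansion at $x$.

\begin{theorem}[Harnack inequality]\label{thm:harnack}
Let $0\le\kappa<1$, $K\ge0$, and assume that $\Ric\ge-K$ on $B_R$. Let $u:B_R\to[0,\infty)$ be continuous, with $\cC_\kappa(\Hess u)\ge0$ and $\cC_\kappa(\Hess(-u))\ge0$ on $B_R$ in the viscosity sense. Then
\[
\sup_{B_{R/2}}u\le C(n,\kappa,KR^2)\inf_{B_{R/2}}u\,.
\]
\end{theorem}

\begin{remark}
The theorem applies to non-negative $C^2$ solutions of $\tr(a\Hess u)=0$ with $|a-\Id|\le\kappa$, and no regularity of $a$ is needed. Up to multiplying a positive definite $a$ by a positive function, this assumption is the Cordes condition $(\tr a)^2\ge(n-\kappa^2)|a|^2$.
\end{remark}

\begin{theorem}[Local maximum principle]\label{thm:max}
There exists $\Lambda_n>0$, depending only on $n$, with the following property. Assume that $\Ric\ge-R^{-2}$ on $B_R$. Let $f:B_R\to[0,1]$ be upper semicontinuous and satisfy
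\[
\Delta f+|\Hess f|+|\nabla f|^2\ge\Lambda_nR^{-2}\qquad\text{on }\{f>0\}
\]
in the viscosity sense. Then $f(o)\le1/2$.
\end{theorem}

\begin{theorem}[Sharpness]\label{thm:counter}
Let $\kappa>1$ and $\Lambda>0$. For each of the two statements below there are a complete Ricci-flat four-manifold $M$, a point $o\in M$, and a smooth symmetric tensor field $a$ on $B_1$ with
\begin{equation}\label{eq:admissible}
|a-\Id|\le\kappa\,,\qquad\tfrac14\Id\le a\le2\,\Id\,,
\end{equation}
for which the statement holds:
\begin{itemize}
\item[(i)] there is a smooth $f:B_1\to(1/2,1)$ with $\tr(a\Hess f)\ge\Lambda$;
\item[(ii)] there is a smooth $u>0$ on $B_1$ with $\tr(a\Hess u)=0$ and $\sup_{B_{1/2}}u\ge\Lambda\inf_{B_{1/2}}u$.
\end{itemize}
\end{theorem}

Taking products with $\R^{n-4}$ gives examples in every dimension $n\ge4$.

\section{Proof of the main results}

We begin with the counterpart of the Hopf--Lax step of \cite{GMS}. Write $\mathcal Q_t$ for the Hopf--Lax semigroup on $\overline{B_8}$ and set
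\[
f_t(x):=-\mathcal Q_t(-f)(x)=\max_{y\in\overline{B_8}}\Big\{f(y)-\frac{\dist^2(x,y)}{2t}\Big\}\,.
\]

\begin{lemma}[Stability under the Hopf--Lax semigroup]\label{lem:HL}
Let $(M,o)$ be normalized, $\kappa\in[0,1]$ and $b,\Lambda\in\R$. Let $f:B_{100}\to[0,1]$ be upper semicontinuous, with $\cC_\kappa(\Hess f)+b|\nabla f|^2\ge\Lambda$ on $\{f>0\}$ in the viscosity sense. Then, for all small $t>0$, the following hold in $B_7$:
\begin{itemize}
\item[i)] $f_t$ is Lipschitz, $f\le f_t\le1$, and $\Delta f_t\ge-C/t$ in the sense of distributions;
\item[ii)] $\cC_\kappa(\Hess f_t)+b|\nabla f_t|^2+|\nabla f_t|\ge\Lambda$ on $\{f_t>0\}$ in the viscosity sense.
\end{itemize}
\end{lemma}

\begin{proof}
Item i) follows from the Laplacian comparison, because a distributional lower bound on the Laplacian passes to suprema of equi-Lipschitz functions.

Let $\chi$ touch $f_t$ from above at a point $x$ with $f_t(x)>0$, and let $y$ attain the maximum. Then $f(y)>0$ and $\dist(x,y)\le\sqrt{2t}$. For small $t$ this distance is below the injectivity radius on $\overline{B_8}$. Since $\chi+\dist^2(\cdot,y)/2t$ has a local minimum at $x$, we have $|\nabla\chi(x)|=\dist(x,y)/t$.

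Let $\Pi:T_yM\to T_xM$ be parallel transport along the minimizing geodesic, and put $D(\xi):=\dist^2(\exp_x\Pi\xi,\exp_y\xi)$. By the first and second variation formulas, $\nabla D(0)=0$ and $\nabla^2D(0)\le C_M\dist^2(x,y)\Id$. Here $C_M$ depends on the sectional curvature on $\overline{B_8}$. The function
\[
\exp_y\xi\longmapsto\chi(\exp_x\Pi\xi)+D(\xi)/2t
\]
touches $f$ from above at $y$. Hence
\[
\Lambda\le\cC_\kappa(\Hess\chi(x))+b|\nabla\chi(x)|^2+nC_M\sqrt{2t}\,|\nabla\chi(x)|\,,
\]
which gives ii) for small $t$.
\end{proof}

The sectional curvature only affects how small $t$ must be. This is harmless, because the constant in the next statement does not depend on the size of the distributional bound.

\begin{proposition}[Key estimate]\label{prop:key}
Let $(M,o)$ be normalized, $\Lambda\ge0$ and $m^2:=1+\Lambda$. Let $\psi:B_3\to[0,1]$ be Lipschitz, with distributional Laplacian bounded from below, and assume that
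\begin{equation}\label{eq:psi}
\cC_1(\Hess\psi)+|\nabla\psi|^2+|\nabla\psi|\ge\Lambda\qquad\text{on }\{\psi>0\}
\end{equation}
in the viscosity sense. If $G\in W^{1,2}(B_3)$ satisfies $G\ge\psi$ and $(m^2-\Delta)G\ge0$, then
\[
\sup_{B_2}\psi^6\le\frac C{m^2}\int_{B_3}G\,.
\]
\end{proposition}

\begin{proof}
We may assume that $\psi\not\equiv0$ on $B_2$. Set $r_i:=2+2^{-i}$, $k_i:=6\cdot2^i$ and $G_0:=G$. We construct $G_i\in W^{1,2}(B_{r_i})$ with $G_i\ge\psi^{k_i}$ and $(m^2-\Delta)G_i\ge0$, such that the numbers $Y_i:=m^{-2}\int_{B_{r_i}}G_i$ satisfy
\begin{equation}\label{eq:iteration}
Y_{i+1}\le C^{i+1}Y_i^2\,.
\end{equation}
This suffices. Indeed \eqref{eq:iteration} gives $Y_i^{1/2^i}\le CY_0$, while $\int_{B_2}(\psi^6)^{2^i}\le m^2Y_i$, and we can let $i\to\infty$.

\smallskip
\emph{Step 1: the envelope.} Given $G_i$, write $k=k_i$ and $B=B_{r_i}$. Let $F$ and $g$ be given by Lemma \ref{lem:obstacle} with obstacle $\psi^k$, majorant $G_i$ and $\sigma=0$. By the strong maximum principle $F>0$. Put
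\[
W:=\log F\,,\qquad Q:=|\nabla W|^2\,,\qquad S:=\Hess W\,,\qquad j:=g/F\ge0\,,
\]
so that
\begin{equation}\label{eq:W}
\Delta W=m^2-Q-j\,.
\end{equation}
At almost every point of $\{j>0\}$, the function $e^{W/k}$ has a second order expansion and touches $\psi$ from above, and $0<\psi\le1$. Its Hessian there is $\frac\psi k(S+\frac1k\nabla W\otimes\nabla W)$. Thus \eqref{eq:psi}, $k\ge6$ and \eqref{eq:W} give
\[
\Lambda\le\frac{k\Lambda}\psi\le\Delta W+|S|+\frac3kQ+\sqrt Q\le m^2-j+|S|+1\,.
\]
Therefore $|S|\ge j-2$ almost everywhere in $B$. Setting
\[
T:=(|S|-j)^2+j(m^2+Q)\,,
\]
we deduce that
\begin{equation}\label{eq:T1}
|S|^2-j^2+j(m^2+Q)\ge T-4j\,.
\end{equation}
Moreover, \eqref{eq:W} and $|\Delta W|\le\sqrt n|S|$ imply $|Q-m^2|\le\sqrt n\,\big||S|-j\big|+(\sqrt n+1)j$. We multiply by $|Q-m^2|$, use $|Q-m^2|\le Q+m^2$ in the last term, and obtain
\begin{equation}\label{eq:T2}
(Q-m^2)^2\le CT\,.
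\end{equation}

\smallskip
\emph{Step 2: the Bochner identity.} Let $\zeta\ge0$ be Lipschitz with compact support in $B$. We apply \eqref{eq:bochner} with $h=\zeta F^2$. Since $\nabla h=F^2\nabla\zeta+2h\nabla W$ and
\[
-\int2hS(\nabla W,\nabla W)=-\int h\nabla Q\cdot\nabla W=\int(Q-m^2)\dive(h\nabla W)\,,
\]
the right hand side of \eqref{eq:bochner} equals $-\int j\dive(h\nabla W)-\int F^2S(\nabla\zeta,\nabla W)$. Also $\dive(h\nabla W)=h(m^2+Q-j)+F^2\nabla\zeta\cdot\nabla W$. Hence
\begin{multline}\label{eq:identity}
\int\zeta F^2\big(|S|^2-j^2+j(m^2+Q)+\Ric(\nabla W,\nabla W)\big)\\
=-\int F^2\big(S(\nabla\zeta,\nabla W)+j\nabla\zeta\cdot\nabla W\big)\,.
\end{multline}
The last bracket is bounded in absolute value by
\[
\big(\big||S|-j\big|+2j\big)|\nabla\zeta|\sqrt Q\le\frac12\zeta T+2\frac{|\nabla\zeta|^2}\zeta(Q+j)\,.
\]
Let $0\le\eta\le1$ have compact support in $B$, with $\eta=1$ on $B_{r_{i+1}}$ and $|\nabla\eta|\le L:=2^{i+2}$. Choose $\zeta=\eta^{2N+4}$ and set $\mu:=\eta^{2N}F^2\meas$. From \eqref{eq:T1} and \eqref{eq:identity} we get
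\begin{equation}\label{eq:T3}
\int\eta^4T\di\mu\le CL^2\int\eta^2(Q+j)\di\mu\,.
\end{equation}

\smallskip
\emph{Step 3: the reverse H\"older inequality.} Testing $(m^2-\Delta)F=jF$ with $\eta^{2N+l}F$ gives
\begin{equation}\label{eq:energy}
\Big|\int\eta^l(j-Q-m^2)\di\mu\Big|\le\frac12\int\eta^lQ\di\mu+CL^2\mu(B)\,,\qquad l=2,4\,.
\end{equation}
We insert in \eqref{eq:T3} the case $l=2$, and then the bound $Q\le m^2+C\sqrt T$ from \eqref{eq:T2}. By Young's inequality,
\[
\int\eta^4T\di\mu\le Cm^2L^4\mu(B)\,.
\]
Since $T\ge m^2j$, the case $l=4$ of \eqref{eq:energy} now yields
\begin{equation}\label{eq:cacc}
\int\eta^4(Q+m^2)\di\mu\le CL^4\mu(B)\,.
\end{equation}
By \eqref{eq:sobolev} it follows that $\|\eta^{N+2}F\|_{2N/(N-2)}\le CL^2\mu(B)^{1/2}$. On the other hand, H\"older's inequality gives
\[
\mu(B)^{1/2}=\|\eta^NF\|_2\le\|\eta^{N+2}F\|_{2N/(N-2)}^{N/(N+2)}\,\|F\|_{L^1(B)}^{2/(N+2)}\,.
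\]
Thus $\mu(B)^{1/2}\le CL^N\|F\|_{L^1(B)}$. Recalling that $F\le G_i$, we conclude from \eqref{eq:cacc} that
\begin{equation}\label{eq:reverse}
\int_{B_{r_{i+1}}}\big(|\nabla F|^2+m^2F^2\big)\le CL^{2N+4}\Big(\int_BG_i\Big)^2\,.
\end{equation}

\smallskip
\emph{Step 4: the next majorant.} Let $P\in W^{1,2}_0(B_{r_{i+1}})$ solve $(m^2-\Delta)P=m^2F^2+2|\nabla F|^2$, and define $G_{i+1}:=F^2+P$. Then $G_{i+1}\ge\psi^{2k}$ and $(m^2-\Delta)G_{i+1}=2Fg\ge0$. Finally, \eqref{eq:L1} and \eqref{eq:reverse} give \eqref{eq:iteration}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
By scaling we may take $R=100$, so that $(M,o)$ is normalized. By Lemma \ref{lem:HL}, for small $t$ we can apply Proposition \ref{prop:key} with $\psi=f_t$, $\Lambda=10^{-4}\Lambda_n$ and $G=1$. We obtain $f(o)^6\le C/\Lambda_n$, and it is enough to choose $\Lambda_n$ large.
\end{proof}

For the Harnack inequality we need a substitute for the Alexandrov--Bakelman--Pucci estimate. In the next lemma, and in the proof of Theorem \ref{thm:harnack}, constants may also depend on $\kappa$.

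\begin{lemma}[Growth lemma]\label{lem:growth}
Let $0\le\kappa<1$. There are $\theta,c_0\in(0,1)$, depending only on $n$ and $\kappa$, with the following property. Let $(M,o)$ be normalized and let $u:B_{100}\to[0,\infty)$ be continuous, with $\cC_\kappa(\Hess(-u))\ge0$ in the viscosity sense. If $\meas(\{u<1\}\cap B_1)\le\theta$, then $u\ge c_0$ on $B_2$.
\end{lemma}

\begin{proof}
For a large $L$ to be chosen, let $f:=\big(-L^{-1}\log(u+e^{-L})\big)_+$. It takes values in $[0,1]$ and vanishes on $\{u\ge1\}$. By the chain rule and subadditivity,
\[
\cC_\kappa(\Hess f)\ge(1-\kappa)L|\nabla f|^2\qquad\text{on }\{f>0\}
\]
in the viscosity sense. Since $f$ is continuous, $f_t\to f$ uniformly on $B_7$. Fix $t$ so small that Lemma \ref{lem:HL} applies and $f_t<1/2$ on $\{u\ge1\}\cap B_7$.

Let $F$ and $g$ be given by Lemma \ref{lem:obstacle} on $B_6$, with $m=1$, $\varphi=f_t$, $G=1$ and $\sigma=1-\frac12\mathbf 1_{B_{1/2}}$. By the maximum principle $1/2\le F\le1$. In particular $g=0$ a.e. on $\{u\ge1\}$, and $|\Delta F+g|\le1$. Testing the equation with $1-F$ gives $\int|\nabla F|^2\le C$.

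We claim that $\int_{B_4}g$ can be made as small as we wish. Using $F$ as a test function for $f_t$, we find
\begin{equation}\label{eq:contact}
g+(1-\kappa)L|\nabla F|^2\le\kappa|\Hess F|+|\nabla F|+1\qquad\text{a.e. on }\{g>0\}\,.
\end{equation}
Thus $|\Delta F|\le\kappa|\Hess F|+|\nabla F|+2$ a.e. in $B_6$. As $\kappa<1$, applying \eqref{eq:bochner} to $F$, with $h$ the square of a cut-off function, gives $\int_{B_5}|\Hess F|^2\le C$. Multiplying \eqref{eq:contact} by $g$, we then obtain
\begin{equation}\label{eq:gbound}
\int_{B_5}\big(|\Hess F|^2+g^2+Lg|\nabla F|^2\big)\le C\,,
\end{equation}
with $C$ independent of $L$. In particular $\int_{B_1}g\le C\sqrt\theta$.

Fix $\delta\in(0,1/2)$. Let $\omega(s)$ be equal to $1$ for $s\le\delta^2$, equal to $0$ for $s\ge\delta$, and affine in $\log s$ in between. The vector field $X:=\omega(|\nabla F|)\nabla F$ satisfies $|X|\le\delta$. Outside $B_{1/2}$ we have $\Delta F\le-g$, and hence
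\[
\omega(|\nabla F|)\,g\le-\dive X+\frac{|\Hess F|}{|\log\delta|}\,.
\]
We integrate this against a cut-off function equal to $1$ on $B_4\setminus B_1$ and supported in $B_5\setminus B_{1/2}$. We also use $1-\omega(|\nabla F|)\le\delta^{-4}|\nabla F|^2$ and \eqref{eq:gbound}. The result is
\begin{equation}\label{eq:gsmall}
\int_{B_4}g\le C\Big(\sqrt\theta+\delta+\frac1{|\log\delta|}+\frac1{\delta^4L}\Big)\,,
\end{equation}
which proves the claim.

Let $P\in W^{1,2}_0(B_4)$ solve $(1-\Delta)P=g$. The function $v:=1-F+P\ge0$ solves $(1-\Delta)v=\frac12\mathbf 1_{B_{1/2}}$ in $B_4$. By the Laplacian comparison, for $A=A(n)$ large the function $v_0:=e^{-A\dist^2(\cdot,o)}-e^{-16A}$ satisfies $(1-\Delta)v_0\le C\mathbf 1_{B_{1/2}}$. Hence $v\ge cv_0\ge c_1$ on $B_3$, for some $c_1=c_1(n)\in(0,1)$. Therefore
\[
\psi:=(f_t-1+c_1)_+\le P\qquad\text{on }B_3\,.
\]
Proposition \ref{prop:key}, with $\Lambda=0$ and $G=P$, and \eqref{eq:L1} give $\sup_{B_2}\psi^6\le C\int_{B_4}g$. By \eqref{eq:gsmall} we can choose $\theta$, $\delta$ and then $L$ so that $\psi\le c_1/2$ on $B_2$. Then $f\le1-c_1/2$ on $B_2$, which means that $u\ge e^{-L}(e^{c_1L/2}-1)$ there.
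\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
What remains is the covering argument of \cite{KS}, see also \cite{Cabre}. By chaining, it suffices to prove $u(x)\le C\inf_Bu$ for $B=B_r(x)$, where $x\in B_{R/2}$ and $r=10^{-4}\min\{R,K^{-1/2}\}$. After adding an arbitrarily small constant to $u$ and multiplying by a positive one, we may assume that $\inf_Bu=1/2$.

Let $\lambda:=2c_0^{-4}$ and $E_k:=\{u>\lambda^k\}\cap B$ for $k\ge0$. For $y\in E_k$ put $\rho:=\dist(y,B\setminus E_k)\in(0,2r]$. The set $B_\rho(y)\cap B$ is contained in $E_k$, and it contains a ball $B'$ of radius $\rho/4$. The ball $16B'$ meets $\{u\le\lambda^k\}$. Applying Lemma \ref{lem:growth} four times, after rescaling, we see that necessarily $\vol(B'\setminus E_{k+1})>\theta\vol(B')$. By Vitali's covering lemma for the balls $B_\rho(y)$, it follows that $\vol(E_k)\le C\vol(E_k\setminus E_{k+1})$. Hence, for some $\eps=\eps(n,\kappa)>0$,
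\begin{equation}\label{eq:decay}
\vol(\{u>s\}\cap B)\le Cs^{-\eps}\vol(B)\qquad\text{for all }s>0\,.
\end{equation}

Let $\beta:=n/\eps$, let $y$ maximize $(1-\dist(\cdot,x)/r)^\beta u$ on $B$, and put $d:=1-\dist(y,x)/r$. Fix $\tau=\tau(n,\kappa)\in(0,1)$ with $2((1-\tau)^{-\beta}-1)<c_0$. On $B_{\tau dr}(y)$ the function
\[
v:=2(1-\tau)^{-\beta}-2u/u(y)
\]
is non-negative and satisfies $\cC_\kappa(\Hess(-v))\ge0$. Moreover $v(y)<c_0$. By Lemma \ref{lem:growth} and Bishop--Gromov, the set where $v<1$ has volume at least $cd^n\vol(B)$. On this set $u>u(y)/2$, so \eqref{eq:decay} gives $d^nu(y)^\eps\le C$. Thus $u(x)\le d^\beta u(y)\le C$.
\end{proof}

We turn to the counterexamples, which live on multi-Taub--NUT spaces \cite{Hawking,GH}. For small $\ell>0$ set
\[
\eps:=\ell^3\,,\qquad Z:=\ell\Z^3\cap\{|x|\le2\}\,,\qquad V(x):=1+\sum_{z\in Z}\frac\eps{|x-z|}\,.
\]
There are a complete Ricci-flat four-manifold $M_\ell$ and a smooth proper map $x:M_\ell\to\R^3$ with the following structure. The fibre over each $z\in Z$ is a point. Over $\R^3\setminus Z$ the map is a circle bundle, with metric $V|\mathrm dx|^2+V^{-1}\vartheta^2$ and $\mathrm d\vartheta=*\mathrm dV$.

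A smooth function $U$ on $\R^3$ defines a smooth function on $M_\ell$. Write $D$ for Euclidean derivatives. In the natural orthonormal frame, with the vertical vector last, the formulas for a conformal change and for a Riemannian submersion give
\begin{equation}\label{eq:GH}
\begin{gathered}
V\Hess U=D^2U+\mathsf B\Big(-\frac{DV}{2V},DU\Big)\,,\\
\mathsf B(e,\xi):=\begin{pmatrix}e\otimes\xi+\xi\otimes e-(e\cdot\xi)\Id&e\times\xi\\(e\times\xi)^{\mathsf T}&e\cdot\xi\end{pmatrix}.
\end{gathered}
\end{equation}
Here the sign of the vertical vector is chosen suitably, and $3\times3$ matrices are extended by zeros.

\begin{lemma}\label{lem:flex}
Let $\kappa>1$ and $\Lambda,\tau>0$. Let $f\in C^\infty(\R^3)$ have no critical points. For all small $\ell$ there are a smooth function $U$ and a smooth symmetric tensor field $a$ on $\{|x|\le1\}\subset M_\ell$ such that \eqref{eq:admissible} holds, $|U-f|\le\tau$ and $\tr(a\Hess U)\ge\Lambda$.
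\end{lemma}

\begin{proof}
We add to $f$ a small periodic subsolution which has cusps on $Z$. The cusps can be removed because, by \eqref{eq:GH}, the function $f$ has a very large indefinite Hessian near $Z$.

\smallskip
\emph{Step 1: linear algebra.} Fix $0<\beta\le1/20$ with $1+2\beta\le\kappa$. In this proof constants may depend on $\beta$. For $s\in[0,1+\beta]$ and a unit vector $e\in\R^3$, let $a_{s,e}$ have eigenvalue $1+s/3$ on $e$, eigenvalue $1-2s/3$ on $e^\perp\subset\R^3$, and eigenvalue $1$ on the vertical vector. Then $|a_{s,e}-\Id|=s$. Define
\[
\cM(S):=\max_{s,e}\tr(a_{s,e}S)+\beta|S|\,.
\]
This function is Lipschitz and positively homogeneous. For every $S$ we have $\cM(S)=\tr(aS)$ for some $a$ satisfying \eqref{eq:admissible}.

Put
\[
\gamma(s):=\frac{6-4s}{3+s}\,,\quad\mu(s):=\frac{5s}{6-4s}\,,\quad\alpha:=1-\gamma(1+\beta)\,,\quad\mu_*:=\mu(1+\beta)\,.
\]
Since $\gamma$ is decreasing and $\gamma(1)=1/2$, we have $1/2<\alpha<1$. This is where $\kappa>1$ is needed. Let $\mathsf D(e,\xi)$ and $\mathsf K(e)$ be the Euclidean Hessians at $y=e$ of $\xi\cdot y/|y|$ and of $-|y|^\alpha/\alpha$. In an orthonormal basis starting with $e$ and ending with the vertical vector, the diagonals of $\mathsf B$, $\mathsf D$ and $\mathsf K$ are
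\[
(e\cdot\xi)(1,-1,-1,1)\,,\qquad(e\cdot\xi)(0,-1,-1,0)\,,\qquad(1-\alpha,-1,-1,0)\,.
\]
Hence $\tr\big(a_{s,e}(\mathsf B+\mu(s)\mathsf D)\big)=0$ and $\tr(a_{1+\beta,e}\mathsf K)=0$. The last row of $\mathsf B$ has norm $|\xi|$, while those of $\mathsf D$ and $\mathsf K$ vanish. It follows that there is $c_*>0$ such that, for $|e|=|\xi|=1$,
\begin{equation}\label{eq:algebra}
\begin{aligned}
\cM(\mathsf B+\mu\mathsf D)&\ge c_*&&\text{for }0\le\mu\le\mu_*\,,\\
\cM\big(t_1(\mathsf B+\mu_*\mathsf D)+t_2\mathsf K\big)&\ge c_*(t_1+t_2)&&\text{for }t_1,t_2\ge0\,.
\end{aligned}
\end{equation}

\smallskip
\emph{Step 2: a periodic function.} We construct a $\Z^3$-periodic function $\Phi$, smooth outside $\Z^3$, such that for some $r_0\in(0,1/8)$
\[
\cM(D^2\Phi)>0\ \text{ outside }\Z^3\,,\qquad\Phi(y)=-|y|^\alpha/\alpha\ \text{ for }|y|\le r_0\,.
\]
Start from the periodic Green function. It has Laplacian $4\pi$ outside $\Z^3$, and near $0$ it equals $1/|y|+H(y)$ with $H$ smooth.

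For a small $r_1$, replace $1/r$ on $(0,r_1]$ by the function $h$ which equals $1/r$ near $r_1$ and solves $rh''=-\gamma(s(r))h'$. Here $s(r)\in[0,1+\beta]$ is smooth, vanishes near $r_1$, and equals $1+\beta$ near $0$. Then $\tr(a_{s(r),y/r}D^2h)=0$ and $|D^2h|\ge|h'|/r\ge r_1^{-3}$. So $\cM(D^2h+D^2H)>0$ if $r_1$ is small.

By symmetry $DH(0)=0$. We can therefore cut $H-H(0)$ off near $0$, keeping its Hessian bounded independently of $r_1$, and the inequality persists. We do this at every lattice point. Subtracting a constant and multiplying by a positive one gives $\Phi$.

\smallskip
\emph{Step 3: the subsolution.} Given $x$ with $|x|\le1$, let $z\in Z$ be a nearest point, and put
\[
r:=|x-z|\,,\qquad e:=\frac{x-z}r\,,\qquad\xi:=Df(z)\,,\qquad\omega:=\frac\eps{2r^2V}\,.
\]
Comparing sums with integrals, we find a constant $V_z\in[1,C]$ such that
\[
V=V_z+\eps/r+O(\ell)\,,\qquad-DV/(2V)=\omega e+O(1)\,.
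\]
Let $\delta>0$ be small. Choose a smooth $\chi:[0,\infty)\to[0,\mu_*]$ with $|s\chi'|+|s^2\chi''|\le\delta$, such that $\chi=0$ on $[0,1/\delta]$ and $\chi=\mu_*$ on some $[T,\infty)$. Let $\eta$ be a smooth cut-off function, equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. For a large $A$ define
\[
U:=f+\frac\eps{2V_z}\chi(r/\eps)\eta(r/\ell)\,\xi\cdot e+U'\,,\qquad U':=A\ell^2\big(1-\eta(r/\eps)\big)\Phi(x/\ell)\,.
\]
We fix $\delta$ first, then $A$, and then let $\ell\downarrow0$. The function $U$ is smooth and tends to $f$ uniformly. We have
\[
|DU'|+\eps|D^2U'|\le CA\ell^{2\alpha-1}\,,
\]
which tends to $0$ because $\alpha>1/2$. In particular $DU=\xi+O(\delta|\xi|)$ for small $\ell$. Also $V/V_z=1+O(\delta)$ wherever $r\ge\eps/\delta$, and $\omega=O(\ell)$ for $r\ge r_0\ell$. With $\hat\xi:=\xi/|\xi|$, formula \eqref{eq:GH} therefore becomes
\[
V\Hess U=\omega|\xi|\big(\mathsf B(e,\hat\xi)+\chi(r/\eps)\mathsf D(e,\hat\xi)+O(\delta)\big)+D^2U'+E\,,
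\]
where $|E|\le C_f$ and $C_f$ does not depend on $A$ or $\ell$. Choose $\delta$ so that the term $O(\delta)$ changes $\cM$ by at most $c_*/4$. There are three regions.
\begin{itemize}
\item If $0<r\le T\eps$, then $\omega\ge\omega/V\ge c/(T^2\eps)$, while $D^2U'+E=o(1/\eps)$. By the first line of \eqref{eq:algebra}, $\cM(\Hess U)\ge c_*\omega|\xi|/(2V)$, which tends to infinity uniformly.
\item If $T\eps\le r\le r_0\ell$, then $\chi=\mu_*$ and $D^2U'=A(r/\ell)^{\alpha-2}\mathsf K(e)$. By the second line of \eqref{eq:algebra}, $V\cM(\Hess U)\ge c_*A-CC_f$.
\item If $r\ge r_0\ell$, then $V\cM(\Hess U)\ge cA-CC_f-o(1)$, by Step 2 and compactness.
\end{itemize}
In the last two regions $V\le C$. So $\cM(\Hess U)\ge2\Lambda$ outside $Z$, for $A$ large and $\ell$ small.

The set of tensors defined by \eqref{eq:admissible} is compact, convex and independent of the frame. By continuity, at every point, including those over $Z$, it contains some $a$ with $\tr(a\Hess U)\ge2\Lambda$. A partition of unity gives the required smooth field.
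\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $o\in M_\ell$ be the point over the origin. Since $V\ge1$, we have $B_1\subset\Omega:=\{|x|<1\}$. Item (i) is Lemma \ref{lem:flex} for the function $3/4+x_1/10$, with $\tau=1/10$.

For (ii), fix a large $L$. Apply the lemma with $\tau=e^{-L}$ to $-e^{Lx_1}$ and to $1-e^{1-Lx_1}$, obtaining $(U_1,a_1)$ and $(U_2,a_2)$. We use the same small $\ell$ for both, chosen so that $Z$ avoids the unit sphere. Thus $\Omega$ is a smooth domain. Let $\varphi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1/L,\infty)$. Put $a:=(1-\varphi(x_1))a_1+\varphi(x_1)a_2$, and solve
\[
\tr(a\Hess u)=0\ \text{ in }\Omega\,,\qquad u=\varphi(x_1)\ \text{ on }\partial\Omega\,.
\]
Then $0<u<1$ in $\Omega$. We apply the maximum principle to $U_1+u$ on $\Omega\cap\{x_1<0\}$, and to $U_2-u$ on $\Omega\cap\{x_1>1/L\}$. This gives
\[
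u\le e^{Lx_1}+2e^{-L}\ \text{ if }x_1\le0\,,\qquad u\ge1-e^{1-Lx_1}-2e^{-L}\ \text{ if }x_1\ge1/L\,.
\]
A segment of length $s\le1$ on the $x_1$-axis, starting at the origin, lifts to a curve of length $\int\sqrt V\le Cs+O(\ell)$. So $B_{1/2}$ contains points with $x_1=\pm c$, where $c>0$ is universal. Taking $L$ large proves (ii).
\end{proof}

\section{Applications}

The linearized $p$-Laplacian has principal part proportional to $\Id+(p-2)\nu\otimes\nu$, with $|\nu|=1$. For $1<p\le3$ it is covered by Theorem \ref{thm:max}, uniformly in $p$.

\begin{theorem}\label{thm:pharm}
Let $K\ge0$ and assume that $\Ric\ge-K$ on $B_R$. Let $1<p\le3$, and let $v$ be a positive $p$-harmonic function on $B_R$. Then
\[
(p-1)|\nabla\log v|(o)\le C(n)\big(R^{-1}+\sqrt K\big)\,.
\]
\end{theorem}

The function $|x|^{(p-n)/(p-1)}$ on $\R^n\setminus\{0\}$ shows that the factor $p-1$ is optimal as $p\downarrow1$.

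\begin{proof}
Decreasing $R$, we may assume that $K\le R^{-2}$. The function $u:=-(p-1)\log v$ is $C^1$ by \cite{Tolksdorf}, and it is smooth where $w:=|\nabla u|$ is positive. On this set put $y:=\log w$, $\nu:=\nabla u/w$ and $y_\nu:=\nabla y\cdot\nu$. Then
\[
\Delta u=w^2-(p-2)wy_\nu\,,\qquad\nabla_\nu\nu=\nabla y-y_\nu\nu\,.
\]
Substituting in the Bochner formula for $u$ and dividing by $w^2$, we get
\[
\Delta y+(p-2)\Hess y(\nu,\nu)+p|\nabla y|^2=\frac{|\Hess u|^2}{w^2}+2wy_\nu+\Ric(\nu,\nu)\,.
\]
Since $|\Hess u|^2\ge(\Delta u)^2/n$ and $|p-2|\le1$, the right hand side is at least $w^2/n-3w|\nabla y|-K$. With $\gamma:=6n$, Young's inequality gives
\begin{equation}\label{eq:logw}
\Delta y+|\Hess y|+\gamma|\nabla y|^2\ge\frac{w^2}{2n}-K\,.
\end{equation}

Assume that $w(o)>0$, and let $x$ maximize $(R/2-\dist(\cdot,o))w$ on $B_{R/2}$. Put $d:=R/2-\dist(x,o)$ and $r:=\tau d$, where $\tau\in(0,1)$ is defined by $(1-\tau)^{-\gamma}=e^{1/3}$. On $B_r(x)$ we have $w\le w(x)/(1-\tau)$. Hence
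\[
f:=\Big(\frac23+\gamma\log\frac w{w(x)}\Big)_+\,,
\]
extended by $0$ where $w=0$, is continuous on $B_r(x)$ with values in $[0,1]$. On $\{f>0\}$ we have $3w^2\ge w(x)^2$, so \eqref{eq:logw} yields
\[
\Delta f+|\Hess f|+|\nabla f|^2\ge w(x)^2-\gamma r^{-2}\,.
\]
As $f(x)=2/3$, Theorem \ref{thm:max} forces $w(x)^2r^2\le\Lambda_n+\gamma$. Therefore $Rw(o)/2\le dw(x)\le C$.
\end{proof}

Following \cite{HI}, a locally Lipschitz function $u$ is a \emph{weak solution of the inverse mean curvature flow} if
\begin{equation}\label{eq:imcf}
\int\big(|\nabla(u+\xi)|-|\nabla u|+\xi|\nabla u|\big)\di\vol\ge0
\end{equation}
for every compactly supported Lipschitz function $\xi$. For smooth flows, $|\nabla u|$ is the mean curvature of the evolving level sets.

\begin{theorem}\label{thm:imcf}
Let $K\ge0$ and assume that $\Ric\ge-K$ on $B_R$. Every weak solution $u$ of the inverse mean curvature flow on $B_R$ satisfies
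\[
|\nabla u|\le C(n)\big(R^{-1}+\sqrt K\big)\qquad\text{a.e. on }B_{R/4}\,.
\]
\end{theorem}

\begin{proof}
We show that $u$ is locally a limit of Moser's approximations \cite{Moser}, by adapting the uniqueness argument of \cite[Section 2]{HI}. See \cite{BPP} for related approximation results.

If $B_R=M$, then $M$ is closed, and the choice $\xi=-1$ shows that $u$ is constant. Otherwise choose a smooth domain $\Omega$ with $B_{R/2}\subset\Omega\Subset B_R$ and $\partial\Omega\ne\emptyset$. Adding a constant, we may assume that $0\le u\le T$ on $\Omega$. Let $v_p$ be $p$-harmonic in $\Omega$ with boundary values $e^{-u/(p-1)}$, and put $u_p:=-(p-1)\log v_p$. Then $0\le u_p\le T$, $u_p-u\in W^{1,p}_0(\Omega)$, and
\[
\dive\big(e^{-u_p}|\nabla u_p|^{p-2}\nabla u_p\big)=0\,.
\]
Testing with $u_p-u$ shows that $\int_\Omega|\nabla u_p|^p$ stays bounded as $p\downarrow1$. The equation also reads $\dive(|\nabla u_p|^{p-2}\nabla u_p)=|\nabla u_p|^p$. By convexity,
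\begin{equation}\label{eq:pvar}
\int_\Omega\big(|\nabla(u_p+\xi)|^p-|\nabla u_p|^p+p\,\xi|\nabla u_p|^p\big)\ge0
\end{equation}
for all bounded $\xi\in W^{1,p}_0(\Omega)$. By density, \eqref{eq:imcf} holds for the same $\xi$.

Fix $\lambda>0$ with $\lambda\ne1$. Let $q:=(u_p-\lambda u)_+$ if $\lambda>1$, and $q:=(\lambda u-u_p)_+$ if $\lambda<1$. In both cases $q\in W^{1,p}_0(\Omega)$ and $q\le T$. For $s\in[0,T]$ set
\[
A(s):=\int_{\{q>s\}}|\nabla u_p|^p\,,\quad B(s):=\int_{\{q>s\}}\lambda|\nabla u|\,,\quad\hat A(s):=\int_s^TA\,,\quad\hat B(s):=\int_s^TB\,.
\]
Below, $o(1)$ tends to $0$ as $p\downarrow1$, uniformly in $s$. We use that $t\le t^p+p-1$ for $t\ge0$.

If $\lambda>1$, we take $\xi=-(q-s)_+$ in \eqref{eq:pvar} and $\xi=(q-s)_+/\lambda$ in \eqref{eq:imcf}. This gives
\[
A+\hat A\le B+o(1)\,,\qquad B\le A+\hat B/\lambda+o(1)\,.
\]
Adding these, $\hat A\le\hat B/\lambda+o(1)$. Integrating the second inequality, we then get $(1-1/\lambda)\hat B(s)\le\int_s^T\hat B+o(1)$.

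If $\lambda<1$, the opposite test functions give
\[
A\le B+\hat A+o(1)\,,\qquad B+\hat B/\lambda\le A+o(1)\,.
\]
In the same way, $\hat B\le\lambda\hat A+o(1)$ and $(1-\lambda)\hat A(s)\le\int_s^T\hat A+o(1)$.

In both cases Gronwall's lemma yields $\hat A(0)+\hat B(0)\to0$. Hence $\int_\Omega q|\nabla q|\to0$, and $q^2\to0$ in $L^1(\Omega)$ by the Poincar\'e inequality. Since $\lambda$ can be taken arbitrarily close to $1$ from either side, $u_p\to u$ in $L^1(\Omega)$. Theorem \ref{thm:pharm} bounds $|\nabla u_p|$ on $B_{R/4}$ uniformly in $p$, and the bound passes to the limit.
\end{proof}

In the last application Theorem \ref{thm:max} is used for a discontinuous function. For results of this type under sectional or intermediate Ricci curvature bounds we refer to \cite{PRS,MP}.

\begin{theorem}\label{thm:stoch}
Let $M$ be complete, with Ricci curvature bounded from below. Let $\iota:\Sigma\to M$ be a properly immersed hypersurface without boundary whose mean curvature vector $\vec H$ is bounded. Then $\Sigma$ is stochastically complete.
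\end{theorem}

\begin{proof}
Assume not. Stochastic completeness is equivalent to the weak maximum principle at infinity \cite{PRS}. So there are $\varphi\in C^2(\Sigma)$ and $\delta_0>0$ such that $\sup\varphi=0$ and $\Delta_\Sigma\varphi\ge\delta_0$ on $\{\varphi>-\delta_0\}$. For $0<\delta<\delta_0$ define
\[
f(x):=\max\big(\{0\}\cup\{1+\varphi(y)/\delta:\iota(y)=x\}\big)\,.
\]
Since $\iota$ is proper, $f:M\to[0,1]$ is upper semicontinuous. Moreover $\sup f=1$.

Let $\chi$ touch $f$ from above at a point $x$ with $f(x)>0$, and let $y$ attain the maximum. Then $\chi\circ\iota-\varphi/\delta$ has a local minimum at $y$. With $\nu$ a unit normal at $y$,
\[
\frac{\delta_0}\delta\le\Delta\chi-\Hess\chi(\nu,\nu)+\vec H\cdot\nabla\chi\le\Delta\chi+|\Hess\chi|+|\nabla\chi|^2+\frac{|\vec H|^2}4\,.
\]
For small $\delta$, Theorem \ref{thm:max} applies on all balls of a fixed radius. It gives $f\le1/2$ everywhere, a contradiction.
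\end{proof}

\end{document}
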